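\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\Dqc}{\mathsf{D}_{\mathrm{qc}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Uniruled Varieties and $\cD$-Modules]{Reconstruction of Uniruled Varieties from Derived Categories of $\cD$-Modules}
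\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth projective complex variety. Orlov conjectured that $Y$ is determined by its derived category of coherent $\cD$-modules. Assuming that the top Segre number of $Y$ is nonzero, we prove this unless $Y$ is swept out by images of the projective plane. We also prove it for every surface with a nonzero Chern number, hence for every rational surface, and for every smooth hypersurface of dimension at least two. For threefolds with nonzero Segre number, we find all exceptions to the conjecture: they are the pairs of non-isomorphic dual $\PP^2$-bundles over a curve, whose categories are identified by the Radon transform.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $Y$ be a smooth projective complex variety of dimension $n\ge 1$, and let
\[\sD(Y)\]
be the bounded derived category of coherent algebraic $\cD_Y$-modules. Call a smooth projective variety $X$ a \emph{partner} of $Y$ if there is an exact $\C$-linear equivalence $\sD(X)\simeq\sD(Y)$. A conjecture of Orlov, recorded in \cite{Fav}, predicts that every partner of $Y$ is isomorphic to $Y$.

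In \cite{Fav}, Favero proved a theorem, attributed there to Arinkin, that settles the case where both varieties are abelian. In \cite{Tik}, Tikaradze showed that smooth \emph{affine} varieties with Morita equivalent rings of differential operators have isomorphic cotangent bundles. Both arguments pass to a symplectic variety that contains no complete curves. The cotangent bundle of a projective variety contains many. If the variety is uniruled, its cotangent bundle may moreover admit flops, and a birational map of cotangent bundles need not respect the fibers. It is this case that mainly concerns us.

The \emph{Segre number} $s(Y)$ is the degree of the top-dimensional part of $c(\Omega_Y)^{-1}$. Thus $s=c_1^2-c_2$ for surfaces, and $s=c_1^3-2c_1c_2+c_3$ for threefolds. We call $Y$ \emph{admissible} if $s(Y)\ne0$, or $Y$ is of general type, or $Y$ is a rational surface. We say that $Y$ is \emph{swept out by planes} if a very general point of $Y$ lies in the image of a finite morphism $\PP^2\to Y$. We prove:

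\begin{thmA}
Let $Y$ be a smooth projective complex variety and $X$ a partner of $Y$.
\begin{enumerate}
\item \textup{(Theorem \ref{thm:birational})}
If $Y$ is admissible, then there is a birational map $T^*X\dashrightarrow T^*Y$ whose graph is proper over both $T^*X$ and $T^*Y$.
\item \textup{(Theorem \ref{thm:planes})}
If $Y$ is admissible, then either $X\cong Y$, or both $X$ and $Y$ are swept out by planes.
\item \textup{(Corollaries \ref{cor:surfaces} and \ref{cor:hypersurfaces})}
We have $X\cong Y$ in each of the following cases:
\begin{enumerate}
\item $Y$ is a surface with $(c_1^2,c_2)\neq(0,0)$;
\item $Y$ is admissible of Picard number one, and $T_Y$ is not big;
\item $Y$ is a hypersurface in $\PP^{n+1}$, where $n\ge2$.
\end{enumerate}
\item \textup{(Theorem \ref{thm:threefolds})}
If $Y$ is an admissible threefold, then either $X\cong Y$, or $X\cong\PP(V)$ and $Y\cong\PP(V^\vee)$ for a vector bundle $V$ of rank three on a smooth projective curve. Conversely, $\PP(V)$ and $\PP(V^\vee)$ are always partners.
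\end{enumerate}
\end{thmA}

The converse in (4) is the classical Radon transform, performed in a family; it shows that the conjecture needs a restriction such as the one in (2). The content of (4) is that there are no other exceptions. We do not treat non-admissible varieties. In dimension two, these are the surfaces with $c_1^2=c_2=0$.

The argument is divided as follows:
\begin{itemize}
\item In Section \ref{sec:corr}, we give a criterion for a curve that lies in the fibers of an iterated correspondence to remain there when it is deformed. We apply it once in characteristic $p$ and once over $\C$.
\item In Section \ref{sec:kernel}, we reduce the kernel of an equivalence modulo $p$. We show that its support contains the graph of a birational map of degree bounded independently of $p$, and deduce (1).
\item In Section \ref{sec:negative}, we study the curves on which the transform of an ample divisor is negative, and deduce (2). The difficulty is that no flopping contraction is available.
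\item In Section \ref{sec:dual}, we recall the Mukai flop and the Radon transform.
\item In Section \ref{sec:low}, we prove (3) and (4).
\end{itemize}

\subsection*{Notations and Conventions}

Varieties are integral and quasi-projective over an algebraically closed field. A \emph{curve} is a complete variety of dimension one. The \emph{graph} of a rational map is the closure of the graph of a representative. For a vector bundle $V$, we write $\PP(V)$ for the bundle of lines in $V$.

Let $X$ be smooth and projective, and let $\pi:T^*X\to X$ be the projection. Since $\pi$ is affine, it is finite on complete subvarieties. We identify $\Pic(X)$ with $\Pic(T^*X)$; ample line bundles remain ample. Given $g:C\to X$, we regard a section of $g^*\Omega_X$ as a morphism $C\to T^*X$. A subset is \emph{conic} if it is stable under scaling of covectors. If $\xi$ is the class of $\cO(1)$ on $\PP(T^*X)$ and $n=\dim X$, then $s(X)=\xi^{2n-1}$, and $T_X$ is called \emph{big} if $\xi$ is big.

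\section{Proper Correspondences}\label{sec:corr}

This section concerns the equivalence relation generated by a correspondence. Lemma \ref{lem:avoid} takes the place of the quotients of Campana and Koll\'ar (cf.\ \cite[IV.4]{Kol}). It has the advantage of applying to an arbitrary closed subset.

\begin{defi}
Let $S,T$ be varieties.
\begin{enumerate}
\item A \emph{proper correspondence} is a closed subset $\Gamma\subset S\times T$ whose two projections are proper and surjective. For $W\subset S$, we write $\Gamma(W)\subset T$ for the set of points related to a point of $W$. This set is closed if $W$ is closed, and complete if $W$ is complete. Composites of proper correspondences, and the transpose $\Gamma^t$, are proper correspondences. A birational map is called \emph{proper} if its graph is a proper correspondence.
\item A \emph{proper relation} on $S$ is a reflexive and symmetric proper correspondence $R\subset S\times S$, such as $\Gamma^t\circ\Gamma$. We write $R^m$ for its $m$-fold composite. For $W\subset S$, we put
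\[e(W)=\min\{\dim V : V\subset S \text{ is closed, and } W\subset R^m(V)\text{ for some }m\},\]
where $\dim\varnothing=-1$. Thus $e(W\cup W')=\max(e(W),e(W'))$ and $e(R^m(W))=e(W)$.
\item A \emph{family of curves} in $S$ consists of a smooth projective family of curves $\cC\to P$ over a variety and a morphism $\gamma:\cC\to S$ that is nonconstant on each fiber $C_t$. Its \emph{locus} is the closure of $\gamma(\cC)$. It is \emph{vertical} if there is an $m$ such that $\gamma(C_t)\times\gamma(C_t)\subset R^m$ for all $t$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:avoid}
Let $R$ be a proper relation on $S$, and let $Z\subset S$ be closed and nonempty. There are a closed subset $\Delta\subset S$ and an integer $m$ with the following properties.
\begin{enumerate}
\item Every curve $C\subset Z\setminus\Delta$ satisfies $C\times C\subset R^m$.
\item Suppose that a vertical family has locus $W$ with $e(W)=e(Z)$. Then, for each $j$, its general member is disjoint from $R^j(\Delta)$.
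\end{enumerate}
\end{lem}

\begin{proof}
Choose a closed $V$ of dimension $e(Z)$ and an integer $k$ with $Z\subset R^k(V)$. Embed $S$ in a projective space, and choose a hyperplane $\Pi$ that contains no irreducible component of $V$. Put $\Delta=R^k(V\cap\Pi)$ and $m=2k$. Then $e(\Delta)<e(Z)$.

Let $C\subset Z\setminus\Delta$ be a curve. The set $R^k(C)\cap V$ is complete and disjoint from $\Pi$, so it is finite. The closed sets $R^k(v)$, for $v$ in this finite set, cover $C$. One of them therefore contains $C$, which gives (1).

In (2), the members that meet $R^j(\Delta)$ form a closed subset of the parameter space. If all members did, verticality would give $W\subset R^{j'}(\Delta)$ for some $j'$. Then $e(W)<e(Z)$, a contradiction.
\end{proof}

In a cotangent bundle, a curve can be deformed by changing only its covectors. This has the following consequence.

\begin{lem}\label{lem:sections}
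In Lemma \ref{lem:avoid}, suppose that $S=T^*X$. Let $g:C\to X$ be a nonconstant morphism from a smooth curve. Assume that every section of $g^*\Omega_X$ has image in $Z$, and that some section has image disjoint from $\Delta$. Then every section $\sigma$ satisfies $\sigma(C)\times\sigma(C)\subset R^m$, and a nonzero section vanishes nowhere.
\end{lem}

\begin{proof}
The sections that avoid $\Delta$ form a nonempty open subset of $H^0(C,g^*\Omega_X)$. The inclusion holds for them by Lemma \ref{lem:avoid}(1), and hence for all sections because $R^m$ is closed. If $\sigma(x)=0$ and $\sigma(x')\ne0$, then the inclusion for the multiples of $\sigma$ shows that $R^m(\sigma(x))$ contains the closed affine line spanned by $\sigma(x')$. This is impossible, since $R^m(\sigma(x))$ is complete.
\end{proof}

We now explain the role of admissibility.

\begin{prop}\label{prop:nocover}
Let $Y$ be a smooth projective variety of dimension $n$ in characteristic $p>0$, and let $R$ be a proper relation on $T^*Y$. Assume one of the following:
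\begin{enumerate}
\item $K_Y$ is big;
\item $s(Y)\neq0$;
\item $n=2$, $Y$ contains a smooth curve of negative self-intersection, and there is a morphism $\ell:\PP^1\to Y$ with $\ell^*T_Y$ ample.
\end{enumerate}
Then no vertical family of curves has locus $T^*Y$.
\end{prop}

\begin{proof}
Suppose that $\gamma:\cC\to T^*Y$ is such a family. Apply Lemma \ref{lem:avoid} with $Z=T^*Y$. After shrinking the parameter space, we may assume that all members avoid $\Delta$. Then Lemma \ref{lem:sections} applies to $g=\pi\gamma|_{C_t}$, and to its composite with any finite morphism from a smooth curve.

In case (1), $K_Y$ is the sum of an ample and an effective $\mathbb{Q}$-divisor, so $\deg g^*\Omega_Y>0$ for general $t$. Composing $g$ with a Frobenius morphism multiplies this degree by $p$ and preserves the genus. By Riemann--Roch, we eventually obtain more than $n$ independent sections. Some nonzero section then has a zero, contrary to Lemma \ref{lem:sections}.

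For the other cases, let $Q\subset T^*Y\times T^*Y$ be the closure of the set of pairs $(\lambda\gamma(x),\lambda\gamma(x'))$, where $\lambda$ is a scalar and $x,x'$ lie in the same fiber of $\cC$. It is irreducible and conic. It strictly contains the diagonal, and it lies in $R^m$ by Lemma \ref{lem:sections}. As in the proof of that lemma, if one covector of a point of $Q$ vanishes, then so does the other. Hence the projectivization $\PP(Q)$ over $Y\times Y$ has two surjective morphisms
\[q_1,q_2:\PP(Q)\to\PP(T^*Y),\qquad q_1^*\cO(1)\cong\cO_{\PP(Q)}(1)\cong q_2^*\cO(1).\]
The morphism $(q_1,q_2)$ is finite, because $\cO_{\PP(Q)}(1)$ is ample over $Y\times Y$. Moreover, $d=\dim\PP(Q)-(2n-1)$ is positive.

Let $A$ be ample on $\PP(T^*Y)$, and let $\delta>0$ be the degree of the generic fiber of $q_2$ with respect to $q_1^*A$. Then
\[\delta\, s(Y)=q_2^*\xi^{2n-1}\cdot q_1^*A^d=q_1^*(\xi^{2n-1}\cdot A^d)=0.\]
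This excludes case (2).

In case (3), the conormal bundle of the negative curve defines a curve $C_0\subset\PP(T^*Y)$ with $\xi\cdot C_0<0$. Since $d>0$, there is an irreducible surface $W\subset\PP(Q)$ with $q_1(W)=C_0$. The line bundle $N=\cO(-1)|_W$ is nef, and it is a subbundle of $h^*\Omega_Y$, where $h:W\to Y$ is induced by $q_2$. A curve contracted by $h$ has nonpositive, hence zero, $N$-degree. It would therefore be contracted by both $q_1$ and $q_2$, which is impossible. Thus $h$ is finite and surjective. On a curve in $W\times_Y\PP^1$ that dominates $\PP^1$, the nef line bundle $N$ is now a subbundle of the pullback of $\ell^*\Omega_Y$. That pullback is a sum of line bundles of negative degree, a contradiction.
\end{proof}

\section{The Kernel of an Equivalence}\label{sec:kernel}

Throughout this section, $Y$ is admissible and $X$ is a partner of $Y$. We construct a proper birational map between their cotangent bundles. The method of passing to centers modulo $p$ and returning by means of a degree bound goes back to \cite{BK}, and was used for affine varieties in \cite{Tik}. For supports of $\cD$-modules modulo $p$ and bounds on their degrees, cf.\ \cite{Bit}.

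Let $\Lambda$ be a field or a regular finitely generated ring. For a smooth projective $\Lambda$-scheme $X$, let $\cD_X$ be the sheaf of crystalline differential operators relative to $\Lambda$, and let $\Dqc(X)$ be the derived category of quasi-coherent $\cD_X$-modules. Its compact objects are the bounded complexes with coherent cohomology, and it is generated by the modules $\cD_X\otimes\cO_X(i)$. The same holds for right modules and for bimodules. A \emph{kernel} from $X$ to $Y$ is a complex $K$ of quasi-coherent $\cD_X^{\mathrm{op}}\boxtimes\cD_Y$-modules on $X\times Y$. It defines a functor
\[\Phi_K(M)=R\mathrm{pr}_{Y*}(K\otimes^L_{\cD_X}M).\]
Kernels are composed in the usual way, compatibly with base change. The identity kernel is $\cD_X$, placed on the diagonal.

We begin by spreading out the equivalence.

\begin{lem}\label{lem:spread}
There are a regular finitely generated subring $\Lambda\subset\C$, smooth projective models of $X,Y$ over $\Lambda$, and mutually inverse kernels $K,K'$ between these models. The kernels can be taken bounded, with $\Lambda$-flat cohomology sheaves that are coherent over each of the two subalgebras obtained by replacing one of the sheaves $\cD$ by $\cO$.
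\end{lem}

\begin{proof}
We first work over $\C$. The bounded derived category of an abelian category has a unique dg enhancement \cite{CNS}. Hence the standard enhancements of $\sD(X)$ and $\sD(Y)$ are quasi-equivalent, and so are their ind-completions $\Dqc(X)$ and $\Dqc(Y)$. Continuous functors between dg categories of modules are given by bimodules \cite{Toe}. By the K\"unneth formula for the above generators, these bimodules are kernels. We thus obtain mutually inverse kernels $K,K'$.

An equivalence preserves compact objects. So $R\mathrm{pr}_{Y*}(K\otimes\cO_X(i))=\Phi_K(\cD_X\otimes\cO_X(i))$ is bounded and coherent for every $i$. Embed $X$ in $\PP^N$. Beilinson's resolution of the diagonal expresses $K$, as a complex of $\cO_{\PP^N}\boxtimes\cD_Y$-modules, as an iterated extension of the complexes
\[\Omega^i_{\PP^N}(i)\boxtimes R\mathrm{pr}_{Y*}(K\otimes\cO_X(-i))[i],\qquad 0\le i\le N.\]
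Hence $K$ is bounded and coherent over $\cO_X\boxtimes\cD_Y$. It also induces an equivalence on right modules, so it is coherent over $\cD_X^{\mathrm{op}}\boxtimes\cO_Y$. The same applies to $K'$.

Now choose models over some $\Lambda$. The coherence assertions are witnessed by finitely many relations among local generators, so they persist after enlarging $\Lambda$. Generic freeness, applied to associated graded modules, gives flatness. By finiteness of projective direct images, $\Phi_K$ and $\Phi_{K'}$ preserve compact objects over $\Lambda$. Since $K$ and $K'$ lie in the thick subcategories generated by external products of compact objects, $K'\circ K$ and $K\circ K'$ are compact kernels. Their isomorphisms with the identity kernels, which are also compact, therefore descend from $\C$ to a finitely generated subring.
\end{proof}

Let $s:\Lambda\to k=\overline{\mathbb{F}}_p$ be a geometric closed point. The Frobenius twist $X_s^{(1)}$ is another geometric fiber of $X$ over the same closed point. Put
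\[S=T^*X_s^{(1)},\qquad T=T^*Y_s^{(1)}.\]
By \cite[\S2]{BMR}, $\cD_{X_s}$ is an Azumaya algebra of rank $p^{2\dim X}$ on $S$. Its center is generated by the elements $f^p$ for functions $f$, and $\partial^p-\partial^{[p]}$ for vector fields $\partial$. Thus $K_s$ is a bounded complex of coherent modules over an Azumaya algebra on $S\times T$, and $\Phi=\Phi_{K_s}$ is an equivalence.

A rational surface with vanishing Segre number has $c_1^2=6$, and so contains a $(-1)$-curve. After enlarging $\Lambda$, we may therefore assume that every geometric closed fiber of $Y$ satisfies one of the hypotheses of Proposition \ref{prop:nocover}.

\begin{lem}\label{lem:modp}
There is a proper birational map $\varphi_s:S\dashrightarrow T$. It restricts to an isomorphism $S_0\to T_0$ of dense open subsets over which $\Phi$ is a shift of a Morita equivalence. In particular, $\dim X=\dim Y$.
\end{lem}

\begin{proof}
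Let $\Gamma=\Supp K_s$. By Lemma \ref{lem:spread}, it is finite over $X_s^{(1)}\times T$ and over $S\times Y_s^{(1)}$, hence proper over $T$ and over $S$. Write $E_z$ for the simple module at a closed point $z$. By Nakayama's lemma, $\Supp\Phi(E_z)=\Gamma(z)$. This set is nonempty and connected, because $\Phi(E_z)$ is indecomposable. Furthermore,
\begin{equation}\label{eq:hom}
(z,w)\in\Gamma\iff\Hom^*(\Phi(E_z),E_w)\ne0\iff z\in\Supp\Phi^{-1}(E_w).
\end{equation}
So $\Gamma$ is a proper correspondence, and $\Supp K'_s=\Gamma^t$.

Suppose that no $\Gamma(z)$ is a point. Then $\Gamma\to S$ is nowhere quasi-finite. A geometric point of $\Gamma$ above the generic point of $T$ thus lies on a curve in a fiber of $\Gamma\to S$. Spreading out this curve, we obtain a family with locus $T$ that is vertical for $\Gamma\circ\Gamma^t$. This contradicts Proposition \ref{prop:nocover}.

Hence, for $z$ in a dense open subset $S_1$, the set $\Gamma(z)$ is a point $w$. The complex $\Phi(E_z)$ has no negative self-extensions and has endomorphism ring $k$. It is therefore a shift of $E_w$ (cf.\ \cite[Lemma 4.5]{Huy}; the Azumaya algebra splits on the completion at $w$). By \eqref{eq:hom} and the orthogonality of distinct simple modules, $\Gamma^t(w)=\{z\}$. Consequently $T_1=\Gamma(S_1)$ is the open set $T\setminus\Gamma(S\setminus S_1)$, and $\Gamma\cap(S_1\times T_1)$ is finite and bijective over both $S_1$ and $T_1$.

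It follows that $\Phi$ and $\Phi^{-1}$ preserve the property of having non-dense support. Passing to quotient categories, we get an equivalence between the derived categories of finite-dimensional modules over the generic stalks of $\cD_{X_s}$ and $\cD_{Y_s}$. These stalks are skew fields, and the equivalence is given by the stalk of $K_s$ above the generic points of $S$ and $T$. That stalk is thus a shift of an invertible bimodule. The centers $k(S)$ and $k(T)$ act on it through an isomorphism of fields, which defines $\varphi_s$. The graph of $\varphi_s$ lies in $\Gamma$, so $\varphi_s$ is proper. Shrinking $S_1$ and $T_1$ gives $S_0$ and $T_0$.
\end{proof}

Next we bound the degree of $\varphi_s$. Put $n=\dim X$. Fix a line bundle $A$ on the model of $X$ such that $\mathcal{A}=A\otimes\cO(1)$ is very ample over $\Lambda$ on the compactification $\PP(\Omega_X\oplus\cO_X)$ of $T^*X$. Write $\overline{S}$ for the resulting compactification of $S$. Fix an affine open subset $U$ of the model of $Y$ with \'etale coordinates. Let $u_1,\dots,u_r\in\cD_Y(U)$ be a list consisting of generators of $\cO(U)$ and the coordinate vector fields. Their symbols $f_1,\dots,f_r$ generate $\cO(T^*U)$. On $T$, the function $f_j$ is the central element $u_j^p$.

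\begin{lem}\label{lem:degree}
There is an integer $d$ such that, for all $s$ above a dense open subset of $\Spec\Lambda$, each $\varphi_s^*f_j$ is a quotient of two sections of $\mathcal{A}^d$ on $\overline{S}$.
\end{lem}

\begin{proof}
Write $u=u_j$ and $f=f_j$; we may assume that $f$ is nonconstant. Over the polynomial ring $\Lambda[\tau]$, choose a coherent $\cD_Y$-module $M$ that extends $\cD_U/\cD_U(u-\tau)$. Give each of the finitely many cohomology sheaves $N$ of $\Phi_{K'}(M)$ a good filtration $N_{\le l}$. Over a dense open subset of $\Spec\Lambda[\tau]$, the module $M$ and the graded modules $\operatorname{gr}N$ are flat. Over that subset, these objects commute with specialization, and the polynomial defined by
\[h_N(l)=\chi(N_{\le l}\otimes A^l)\qquad(l\gg0)\]
is the same on all fibers. Specialize to a point $(s,\tau)$ of this subset, with $\tau\in k$ general.

The module $M$ is now torsion on $T$, so each $N$ is torsion on $S$. The sum $\bigoplus_l N_{\le pl}$ is a finitely generated graded module over the Rees algebra of the center of $\cD_{X_s}$, because $\operatorname{gr}\cD_{X_s}$ is finite over the associated graded algebra of the center. It defines a coherent extension $\overline{N}$ of $N$ to $\overline{S}$. Relative Frobenius pulls $A$ back to $A^p$, so
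\[\chi(\overline{S},\overline{N}\otimes\mathcal{A}^l)=h_N(pl).\]
Compare the coefficients of $l^{2n-1}$. We find that the divisor of the torsion sheaf $\overline{N}$, counted with lengths over $\cO_{\overline S}$, has $\mathcal{A}$-degree at most $d\,p^{2n-1}$, where $d$ does not depend on $(s,\tau)$.

On the other hand, $\cD_U$ has rank $p^{2n}$ over its center, and $(u-\tau)^p=f-\tau^p$. So multiplication by $u-\tau$ has determinant $(f-\tau^p)^{p^{2n-1}}$. Above $U$, the divisor of $M$ is therefore $p^{2n-1}\operatorname{div}(f-\tau^p)$. Let $G$ be the divisor of zeros of $\varphi_s^*f-\tau^p$ on $\overline{S}$. Since $\tau$ is general, each component of $G$ meets the part of $S_0$ that maps into $T^*U_s^{(1)}$. A Morita equivalence between Azumaya algebras of equal rank preserves lengths over the center. Hence, for one of the sheaves $N$, the divisor of $\overline{N}$ is at least $p^{2n-1}G$. We conclude that $\deg G\le d$.

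The polar divisor of $\varphi_s^*f$ is linearly equivalent to $G$, so it too has degree at most $d$. A subvariety of degree $\delta$ in a projective space is cut out set-theoretically by forms of degree $\delta$. Thus the polar divisor is bounded above by the divisor of a nonzero section of $\mathcal{A}^d$, and the assertion follows.
\end{proof}

\begin{thm}\label{thm:birational}
If $Y$ is admissible and $X$ is a partner of $Y$, then there is a proper birational map $T^*X\dashrightarrow T^*Y$ over $\C$.
\end{thm}

\begin{proof}
After localizing $\Lambda$, the $r$-tuples of pairs of sections of $\mathcal{A}^d$ on the fibers are parametrized by an affine space over $\Lambda$. Consider the condition that the $r$ quotients be the pullbacks of $f_1,\dots,f_r$ under a proper birational map. Properness means that the graph, closed up in the product of the two compactifications, contains no point with exactly one coordinate at infinity. Over a dense open subset of any integral base, taking closures commutes with passing to fibers. So the condition is constructible, by Noetherian induction.

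By Lemmas \ref{lem:modp} and \ref{lem:degree}, the image of this constructible set in $\Spec\Lambda$ is dense. It therefore contains the generic point, and the set has a $\C$-point above $\Lambda\subset\C$.
\end{proof}

\section{Negative Curves}\label{sec:negative}

From now on we work over $\C$. In this section, $X$ and $Y$ are arbitrary smooth projective varieties of dimension $n$, we put $S=T^*X$ and $T=T^*Y$, and
\[\varphi:S\dashrightarrow T\]
is a proper birational map with graph $\Gamma$. We use the proper relation $R=\Gamma^t\circ\Gamma$ on $S$. The map $\varphi$ is not assumed to preserve the symplectic forms or to commute with scaling.

By Hironaka's theorem, there is a composite $b:\widetilde{T}\to T$ of blow-ups along smooth connected centers of codimension at least two that factors through $\Gamma$. Let $a:\widetilde{T}\to S$ be the induced proper birational morphism. Fix a very ample line bundle $H$ on $Y$.

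\begin{lem}\label{lem:L}
The map $\varphi$ is an isomorphism in codimension one. Let $L\in\Pic(X)$ be the transform of $H$. Then $a^*L\cong b^*H(E)$ for an effective exceptional divisor $E$, and the following hold.
\begin{enumerate}
\item The closed set $\Sigma=a(\Supp E)$ has codimension at least two in $S$. It contains every curve $C\subset S$ with $L\cdot C<0$.
\item If $E=0$, then $X\cong Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Both $S$ and $T$ carry nowhere vanishing volume forms. Their ratio is a rational function $v$ on $\widetilde{T}$ with divisor $K_{\widetilde T/T}-K_{\widetilde T/S}$. Pushing this divisor forward, we see that $v$ is regular on $S$ and $v^{-1}$ is regular on $T$. So $v$ is a unit on $\widetilde{T}$, and $a,b$ have the same exceptional divisors. The pullback of a general member of $|H|$ contains none of them, whence $E\ge0$.

A curve in $S$ that is not contained in $\Sigma$ is the image of a curve in $\widetilde{T}$ that is not contained in $\Supp E$. This gives (1).

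If $E=0$, then every curve contracted by $a$ is contracted by $b$, so $\varphi$ is a morphism. It is proper and birational, has no exceptional divisor, and has a smooth target. It is thus an isomorphism. The composite $X\hookrightarrow S\cong T\to Y$, where $X$ is the zero section, is then finite and a homotopy equivalence. Hence it has degree one and is an isomorphism.
\end{proof}

We call a curve in $S$ \emph{negative} if $L$ has negative degree on it. The next lemma supplies enough negative rational curves for Lemma \ref{lem:avoid} to apply to $\Sigma$.

\begin{lem}\label{lem:lines}
If $E\ne0$, then there is a vertical family of negative rational curves whose locus $W$ satisfies $e(W)=e(\Sigma)$.
\end{lem}

\begin{proof}
Number the blow-ups that make up $b$, starting from $T$. Let $E_i$ be the total transform on $\widetilde{T}$ of the $i$-th exceptional divisor, and let $B_i\subset T$ be its image. Write $E=\sum m_iE_i$.

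Let $t\in b(\Supp E)$. Since $E$ is effective and nonzero near $b^{-1}(t)$, there is an $i$ with $t\in B_i$ and $m_i>0$. Take the largest such $i$. Let $\ell\subset\widetilde{T}$ be the strict transform of a general line in a general fiber of the $i$-th exceptional divisor. Then $E_j\cdot\ell$ is $0$ for $j<i$, is $-1$ for $j=i$, and is nonnegative for $j>i$. If $j>i$ and $m_j>0$, then $t\notin B_j$. In that case $B_j$ misses the general point $b(\ell)$ of $B_i$, so $E_j\cdot\ell=0$. Therefore
\[a^*L\cdot\ell=E\cdot\ell\le-m_i<0.\]
The curves $a(\ell)$ form a family of negative rational curves, and this family is vertical because $b$ contracts $\ell$. Its locus $W_i$ lies in $\Sigma$. The closed set $\Gamma(W_i)$ contains $B_i$, and hence contains $t$.

Every point of $\Sigma$ lies in $\Gamma^t(t)$ for some $t\in b(\Supp E)$. So $\Sigma$ is covered by the finitely many sets $R(W_i)$ obtained in this way, and $e(\Sigma)=e(W_i)$ for one of them.
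\end{proof}

We shall use the following form of the theorem of Cho, Miyaoka and Shepherd-Barron \cite{CMS}.

\begin{thm}\label{thm:CMS}
Let $F$ be a normal projective complex variety. Suppose that an irreducible component of the space of rational curves on $F$ is unsplit, i.e., has no degeneration to a reducible or nonreduced cycle, and that two general points of $F$ lie on one of its members. Then $F$ is a projective space.
\end{thm}

Let $\omega$ be the standard symplectic form on $S$. A subvariety $Z\subset S$ is \emph{coisotropic} if $T_Z^\perp\subset T_Z$ at its general point. Its \emph{leaves} are then those of the foliation $T_Z^\perp$. The dimension count in the next proof is familiar from the study of symplectic contractions and of hyperk\"ahler manifolds \cite{CMS,Wie,AV}. There, completeness of the leaves comes from a contraction or from compactness. Here it comes from Lemmas \ref{lem:avoid} and \ref{lem:lines}.

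\begin{prop}\label{prop:leaves}
Suppose that $E\ne0$. Then there are an integer $m$ and a closed conic coisotropic subvariety $Z\subset\Sigma$, of codimension $c\ge2$ in $S$, with the following properties.
\begin{enumerate}
\item The closure $F$ of a very general leaf of $Z$ is complete and satisfies $F\times F\subset R^m$. Its normalization is $\PP^c$, and $L^{-1}$ is ample on it.
\item $Z$ dominates $X$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of a curve.}
Take $\Delta$ and $m$ from Lemma \ref{lem:avoid}, applied to $\Sigma$. Put $S^\circ=S\setminus\bigcup_jR^j(\Delta)$, so that $R(S^\circ)=S^\circ$. By Lemmas \ref{lem:lines} and \ref{lem:avoid}(2), and since $\C$ is uncountable, $S^\circ$ contains a negative rational curve. Choose one of minimal degree with respect to a fixed ample line bundle. Let $\gamma_0:\PP^1\to S$ be its normalization, and put $g=\pi\gamma_0$.

Every section of $g^*\Omega_X$ has a negative curve as its image, and so maps into $\Sigma$. By Lemma \ref{lem:sections}, $g^*\Omega_X$ has no summand of positive degree. Hence $\Hom(\PP^1,X)$ is smooth at $g$, of dimension $\chi(g^*T_X)$.

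\emph{Its deformations.}
We verify Ran's bound \cite{Ran} in this setting. Near $g$, the cohomology of the pullback of $\Omega_X$ to $\PP^1$ is computed by a map $\delta:V_0\to V_1$ of vector bundles on $\Hom(\PP^1,X)$. The scheme $\Hom(\PP^1,S)$ is the zero scheme of $\delta$ in the total space of $V_0$. The differential induces a surjection $\operatorname{coker}\delta\to H^1(\PP^1,\Omega_{\PP^1})\otimes\cO$, so $\delta$ takes values in a subbundle of corank one. Thus an irreducible component $\cH$ of $\Hom(\PP^1,S)$ through $\gamma_0$, taken with its reduced structure, satisfies
\[\dim\cH\ge\chi(g^*T_X)+\chi(g^*\Omega_X)+1=2n+1.\]
It is stable under reparametrization and scaling. Its locus $Z$ is conic and lies in $\Sigma$, so its codimension $c$ is at least two.

A very general member of $\cH$ maps into $S^\circ$, because $\gamma_0$ does. By Lemma \ref{lem:avoid}(1) and closedness, every $\gamma\in\cH$ satisfies
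\begin{equation}\label{eq:vertical}
\gamma(\PP^1)\times\gamma(\PP^1)\subset R^m.
\end{equation}
In particular, the members through a point $w\in S^\circ$ lie in the projective set $R^m(w)\subset S^\circ$. Inside a projective subset of $S^\circ$, they cannot degenerate to a reducible or nonreduced cycle: one of its components would be a negative rational curve in $S^\circ$ of smaller degree. By bend-and-break \cite[II.5]{Kol}, only finitely many of these curves pass through $w$ and any second point. So the general fiber of $(\ev_0,\ev_\infty):\cH\to Z\times Z$ over its image has dimension one.

\emph{The leaves.}
Let $\gamma\in\cH$ be very general, and put $w=\gamma(0)$ and $w'=\gamma(\infty)$. The component of $\ev_\infty^{-1}(w')$ through $\gamma$ has dimension at least $(2n+1)-(2n-c)=c+1$. The closure $F$ of its image under $\ev_0$ therefore has dimension at least $c$. It is complete, since it lies in $R^m(w')$. By generic smoothness,
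\[T_wZ=\{v(0):v\in T_\gamma\cH\},\qquad T_wF=\{v(0):v\in T_\gamma\cH,\ v(\infty)=0\},\]
where $T_\gamma\cH\subset H^0(\PP^1,\gamma^*T_S)$. For two sections $v,v'$ of $\gamma^*T_S$, the function $\omega(v,v')$ on $\PP^1$ is constant. It is thus zero if $v(\infty)=0$. Hence $T_wF\subset(T_wZ)^\perp$, and equality holds because the right side has dimension $c$.

This shows that $Z$ is coisotropic and that $F$ is the closure of a very general leaf. The leaves are thus the fibers of a rational map, and the pairs of points on a common general leaf form an irreducible variety of dimension $\dim Z+c$. The image of $(\ev_0,\ev_\infty)$ has the same dimension. So two general points of $F$ are joined by a member of $\cH$ contained in $F$, and \eqref{eq:vertical} gives $F\times F\subset R^m$.

These curves lift to the normalization of $F$. Some irreducible component of its space of rational curves contains such lifts through two general points. That component is unsplit, by minimality of the degree and the inclusion $F\subset S^\circ$. Theorem \ref{thm:CMS} now gives (1).

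Suppose that $Z$ does not dominate $X$. Near $\pi(w)$, choose a function $f$ that vanishes on $\pi(Z)$ and has $df\neq0$. The Hamiltonian vector of $f\circ\pi$ at $w$ is nonzero, is tangent to the fiber of $\pi$, and lies in $(T_wZ)^\perp=T_wF$. But $\pi$ is finite on $F$, hence immersive at its general point $w$. This contradiction proves (2).
\end{proof}

\begin{thm}\label{thm:planes}
Let $Y$ be admissible, and let $X$ be a partner of $Y$ with $X\not\cong Y$. Then $X$ and $Y$ are swept out by planes.
\end{thm}

\begin{proof}
Take $\varphi$ from Theorem \ref{thm:birational}. By Lemma \ref{lem:L}(2), $E\ne0$. By Proposition \ref{prop:leaves}, a very general point of $X$ lies in the image of a finite morphism $\PP^c\to X$ with $c\ge2$. For $Y$, use $\varphi^{-1}$.
\end{proof}

\section{Dual Projective Bundles}\label{sec:dual}

This section recalls two classical constructions in the relative form that we need. Let $B$ be a smooth projective variety, possibly a point, and let $V$ be a vector bundle of rank $r+1\ge3$ on $B$. Put $P=\PP(V)$ and $P^\vee=\PP(V^\vee)$. They parametrize the lines $\ell$ and the hyperplanes $\Pi$ in the fibers of $V$.

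The first construction is the Mukai flop.

\begin{lem}\label{lem:flop}
There is a proper birational map $T^*P^\vee\dashrightarrow T^*P$ under which a line bundle of degree $d$ on the fibers of $P\to B$ corresponds to one of degree $-d$ on the fibers of $P^\vee\to B$.
\end{lem}

\begin{proof}
Let $\mathrm{At}$ be the Atiyah bundle of the $\mathrm{PGL}_{r+1}$-torsor of $V$, an extension of $T_B$ by $\mathfrak{sl}(V)$. The tangent space of $P$ at $\ell\subset V_b$ is the quotient of $\mathrm{At}_b$ by the stabilizer of $\ell$ in $\mathfrak{sl}(V_b)$, and similarly for $P^\vee$. Through the trace form, an element $\eta\in\mathrm{At}_b^\vee$ restricts to an endomorphism $\nu\in\mathfrak{sl}(V_b)$. In these terms,
\[T^*P=\{(\ell,\eta):\im\nu\subset\ell\subset\ker\nu\},\qquad
T^*P^\vee=\{(\Pi,\eta):\im\nu\subset\Pi\subset\ker\nu\}.\]
Both project properly onto $\{\eta:\operatorname{rank}\nu\le1\}$, and both projections are isomorphisms where $\nu\ne0$. This defines the map. The complement of that locus has codimension $r\ge2$ on each side. On the locus itself, $\nu$ identifies $V/\Pi$, which has degree $1$, with $\ell$, which has degree $-1$.
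\end{proof}

The second is the Radon transform \cite{Bry}. When $B$ is a point, its invertibility is a special case of the results of \cite{Mar,Yah}.

\begin{lem}\label{lem:radon}
The varieties $P$ and $P^\vee$ are partners.
\end{lem}

\begin{proof}
Let $U\subset P\times_BP^\vee$ be the complement of the incidence divisor, and let $j:U\to P\times P^\vee$ be the inclusion. Consider the convolution on $P\times P$ of the constructible complexes $j_!\C$ and $Rj_*\C$. Its stalk at $(\ell,\ell')$ vanishes unless $\ell$ and $\ell'$ lie over the same point of $B$. In that case they define hyperplanes $H_\ell,H_{\ell'}$ in the fiber $\PP^r$ of $P^\vee$. The pair $(P\times_BP^\vee,U)$ is locally trivial over $P$, so the stalk can be computed on this fiber. If $\ell\ne\ell'$, the two hyperplanes are transverse, and the stalk is
\[H^*(\PP^r\setminus H_{\ell'},\,H_\ell\setminus H_{\ell'})=H^*(\mathbb{A}^r,\mathbb{A}^{r-1})=0.\]
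On the diagonal, the convolution is the compactly supported direct image of $\C$ along the affine bundle $U\to P$, which is $\C[-2r]$. The same computation applies on $P^\vee\times P^\vee$.

The Riemann--Hilbert correspondence thus provides two kernels that are mutually inverse up to a shift. They give an equivalence $\Dqc(P)\simeq\Dqc(P^\vee)$, and we restrict it to compact objects.
\end{proof}

\begin{rem}
Let $B=\PP^1$ and $V=\cO\oplus\cO\oplus\cO(1)$. One of $P,P^\vee$ is the blow-up of $\PP^3$ along a line, which is Fano. The other contains a rational curve with normal bundle $\cO(-1)^{\oplus2}$, and so is not Fano. Both have Segre number $12$. Hence the second alternative in Theorem A(2) does occur. Taking products with projective spaces shows that the unrestricted conjecture fails in every dimension $n\ge3$.
\end{rem}

\section{Surfaces, Hypersurfaces, and Threefolds}\label{sec:low}

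We now apply the preceding results. We use Lazarsfeld's theorem \cite{Laz}: a smooth complex variety that is the image of a finite morphism from $\PP^n$ is isomorphic to $\PP^n$.

\begin{cor}\label{cor:surfaces}
Let $Y$ be a smooth projective surface with $(c_1^2,c_2)\ne(0,0)$. Then every partner of $Y$ is isomorphic to $Y$.
\end{cor}

\begin{proof}
We check that $Y$ is admissible. This holds by definition if $Y$ is rational or of general type. If $Y$ has Kodaira dimension $0$ or $1$, then $c_1^2\le0\le c_2$, so $s(Y)\ne0$. Otherwise $Y$ is a $k$-fold blow-up of a $\PP^1$-bundle over a curve of genus $g\ge1$, and $s(Y)=4(1-g)-2k$. This vanishes only for $g=1$ and $k=0$, in which case $c_1^2=c_2=0$.

If a partner $X$ were not isomorphic to $Y$, then both would be finite images of $\PP^2$ by Theorem \ref{thm:planes}. Both would then be isomorphic to $\PP^2$, a contradiction.
\end{proof}

\begin{cor}\label{cor:hypersurfaces}
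Every partner of $Y$ is isomorphic to $Y$ in each of the following cases:
\begin{enumerate}
\item $Y$ is admissible of Picard number one, and $T_Y$ is not big;
\item $Y\subset\PP^{n+1}$ is a smooth hypersurface, and $n\ge2$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Y$ be admissible of Picard number one, and suppose that it has a partner $X\not\cong Y$. Apply Section \ref{sec:negative} with the roles of $X$ and $Y$ exchanged, so that $L\in\Pic(Y)$. There is a negative curve by Lemma \ref{lem:lines}, so $L^{-1}$ is ample. This has two consequences. First, by Lemma \ref{lem:L}(1), all curves in $T^*Y$ lie in a closed subset of codimension at least two. Second, $L$ has a nonzero section on $T^*Y$, so $H^0(Y,\Sym^jT_Y\otimes L)\ne0$ for some $j>0$. Since $\xi-kL$ is ample for large $k$, and $j\xi+L$ is effective, $T_Y$ is big. This proves (1).

Let $Y$ be a hypersurface of degree $d$ with hyperplane class $h$. From $c(\Omega_Y)^{-1}=(1-dh)(1-h)^{-n-2}$ we obtain
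\[s(Y)=d\binom{2n}{n-1}\Bigl(2+\frac1n-d\Bigr)\ne0.\]
By Corollary \ref{cor:surfaces}, we may assume that $n\ge3$, so that $Y$ has Picard number one. If $d\ge3$, then $T_Y$ is not even pseudoeffective \cite{HLS}, and (1) applies.

Let $d=2$. The restriction of $\Omega_Y$ to a line is $\cO(-2)\oplus\cO(-1)^{n-2}\oplus\cO$. Its sections take as values the isotropic covectors dual to the direction of the line. So curves cover the divisor of isotropic covectors in $T^*Y$, contrary to the first consequence above.

If $d=1$, compose the birational map with the flop of Lemma \ref{lem:flop}. Then $L$ becomes ample, so there are no negative curves. Lemmas \ref{lem:lines} and \ref{lem:L}(2) give $X\cong\PP^n$.
\end{proof}

In dimension three, the planes of Proposition \ref{prop:leaves} fit together into a smooth fibration.

\begin{prop}\label{prop:bundle}
In the setting of Section \ref{sec:negative}, suppose that $n=3$ and $E\ne0$. Then either $X\cong\PP^3$, or $X\cong\PP(V)$ for a vector bundle $V$ of rank three on a smooth projective curve, and $L$ has negative degree on the fibers.
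\end{prop}

\begin{proof}
Take $Z$, $c$ and $m$ from Proposition \ref{prop:leaves}. The leaves are finite over $X$, so $c\le3$. If $c=3$, then $X\cong\PP^3$. Assume that $c=2$. Then $Z$ has dimension four, is conic, and dominates $X$. So its fiber $Z_x$ over a very general $x\in X$ is a finite union of lines.

We claim that $Z_x$ is a single line. Otherwise there are two leaves, with normalizations $\sigma_1,\sigma_2:\PP^2\to S$, that pass through linearly independent covectors at $x$. Since $X$ is a smooth threefold, the fiber product $\PP^2\times_X\PP^2$ contains a curve $C$ through the corresponding point. This curve is finite over each factor, so $L\cdot C<0$. On $C$, both $\sigma_1$ and $\sigma_2$ are sections of the pullback of $\Omega_X$. Every linear combination of them has a negative curve as its image. Hence $\Sigma\cap T_x^*X$ contains a plane for very general $x$, and $\dim\Sigma\ge5$. This contradicts Lemma \ref{lem:L}(1).

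Scaling permutes the leaves of $Z$ without changing their images in $X$. By the claim, these images are the fibers of a rational map $h:X\dashrightarrow B$ to a smooth projective curve, with irreducible general fiber. The tautological one-form of $S$ vanishes on the leaves, because $\PP^2$ has no nonzero one-forms. Thus $Z$ is the closure of $h^*T^*B$. On it, $\omega$ is the pullback of the symplectic form of $T^*B$. The leaves are therefore the sections $h^*\eta$ over the fibers $h^{-1}(t)$, for $\eta\in T_t^*B$.

We next show that $h$ is a morphism. Let $\mu:\widetilde{X}\to X$ resolve $h$, and let $\eta$ be a nonzero rational one-form on $B$. Regard $h^*\eta$ as a rational section of $\mu^*\Omega_X$. It has no pole along a divisor that dominates $B$, since a very general leaf has complete closure. So it is regular above a dense open subset of $B$. If $h$ were not a morphism, some curve contracted by $\mu$ would dominate $B$. A regular section of $\mu^*\Omega_X$ induces the zero one-form on that curve, whereas the pullback of $\eta$ is nonzero. Hence $h$ is a morphism.

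The fiber product $X\times_BX\times_BT^*B$ is irreducible, since it is flat over $B$ with irreducible generic fiber. By Proposition \ref{prop:leaves}(1) and closedness,
\[(h^*\eta(x),\,h^*\eta(x'))\in R^m\]
for all $t\in B$, all $x,x'\in h^{-1}(t)$, and all $\eta\in T_t^*B$. The general fiber of $h$ is smooth and has normalization $\PP^2$, so it is $\PP^2$. By Tsen's theorem, $h$ has a section. Every fiber thus contains a point $x'$ at which $dh\ne0$. If $dh$ vanished at a point $x$ of the same fiber, then the zero covector at $x$ would be related by $R^m$ to a whole line in $T_{x'}^*X$, contrary to properness. Hence $h$ is smooth.

Every fiber of $h$ is now a smooth projective deformation of $\PP^2$, and so is $\PP^2$. Since the Brauer group of $B$ vanishes, $X\cong\PP(V)$. The assertion on $L$ follows from Proposition \ref{prop:leaves}(1).
\end{proof}

We can now classify the partners of admissible threefolds.

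\begin{thm}\label{thm:threefolds}
Let $Y$ be an admissible threefold and $X$ a smooth projective complex variety. Then $X$ is a partner of $Y$ if and only if either $X\cong Y$, or there is a vector bundle $V$ of rank three on a smooth projective curve such that $X\cong\PP(V)$ and $Y\cong\PP(V^\vee)$.
\end{thm}

\begin{proof}
Sufficiency is Lemma \ref{lem:radon}. Conversely, let $X\not\cong Y$ be a partner, and take $\varphi$ from Theorem \ref{thm:birational}. Apply Lemma \ref{lem:L}(2) and Proposition \ref{prop:bundle} to $\varphi$ and $\varphi^{-1}$. Each of $X,Y$ is then $\PP^3$ or a $\PP^2$-bundle over a curve. They are not both $\PP^3$, and $\Pic(X)\cong\Pic(Y)$ by Lemma \ref{lem:L}. So $X\cong\PP(V)$, with $L$ negative on the fibers.

Compose $\varphi$ with the flop of Lemma \ref{lem:flop}. We obtain a proper birational map
\[T^*\PP(V^\vee)\dashrightarrow T^*Y\]
under which the transform of $H$ is positive on the fibers of $\PP(V^\vee)$. Every morphism from $\PP^2$ to a curve is constant, so $\PP(V^\vee)$ has no other structure of $\PP^2$-bundle over a curve. The conclusion of Proposition \ref{prop:bundle} therefore fails for this map, and its divisor $E$ must vanish. By Lemma \ref{lem:L}(2), $Y\cong\PP(V^\vee)$.
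\end{proof}

\end{document}
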